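\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{corol}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\numberwithin{equation}{section}

\def\Gr{{\rm Gr}}
\def\TH{{\rm TH}}
\def\Eu{{\rm Eu}}
\def\taut{{\rm taut}}
\def\val{\operatorname{val}}
\def\C{\mathbb C}
\def\F{\mathbb F}
\def\K{\mathbb K}
\def\N{\mathbb N}
\def\P{\mathbb P}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\O{\mathcal O}
\def\U{\mathcal U}
\def\one{\mathbf 1}
\def\S{\mathsf S}

\title[Transverse quantum cohomology and bases in cluster algebras]
{Transverse Quantum Cohomology of Quiver Grassmannians and Bases in Acyclic Cluster Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
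Dupont realized a distinguished basis of every affine cluster algebra by Euler characteristics of transverse quiver Grassmannians. Beyond affine type, the role of this basis is played by the theta basis of Gross, Hacking, Keel and Kontsevich.

We realize the theta basis by quiver Grassmannians for all acyclic quivers, including the wild ones. Each Laurent coefficient of a theta function is the dimension of a direct factor, which we call \emph{transverse}, of the tautological quantum cohomology of a quiver Grassmannian. The proof rests on a formula valid for every skew-symmetrizable matrix: theta functions count polynomial solutions of the exchange relations. We also show that, for acyclic quivers, the Grassmannians of rigid representations and the fine moduli spaces of stable representations have generically semisimple quantum cohomology.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
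\tableofcontents

\section{Introduction}

A basic problem about cluster algebras is to complete the cluster monomials to a canonical basis. For an acyclic quiver $Q$, the cluster monomials are geometric objects. By \cite{CC,CK}, they are given by the generating functions
$$X_M=\sum_{e}\chi(\Gr_e(M))\,x^{g+Be}$$
of the quiver Grassmannians of rigid representations $M$. One would like an equally geometric description of the other basis elements.

Dupont \cite{Du} gave one for affine $Q$. He considered a basis $\mathcal B(Q)$ modelled on the canonically positive basis of Sherman and Zelevinsky \cite{SZ}. He obtained its elements by replacing $\Gr_e(M)$ with a subset, the transverse quiver Grassmannian, which was later described homologically in \cite{CDE}. In type $\tilde{\mathbb A}$, the basis $\mathcal B(Q)$ is canonically positive \cite{DT}.

For wild quivers a canonically positive basis need not exist \cite{LLZ}. Its natural substitute is the theta basis $\{\vartheta_g\}$ of \cite{GHKK}. This basis is canonically positive for a larger atlas \cite{Man}, and it coincides with $\mathcal B(Q)$ in type $\tilde{\mathbb A}$ \cite{MQ}; see \cite{RS} for all affine types. It is defined by broken lines. Bridgeland \cite{Br} expressed $\vartheta_g$ by framed quiver moduli when $g$ is dominant, and Cheung \cite{Ch} related broken lines to strata of quiver Grassmannians. To our knowledge, no realization of the whole basis by quiver Grassmannians was known for any wild quiver. The obvious candidates give other bases. The whole cohomology of the Grassmannians of a general representation gives the generic basis, and its monodromy invariant part underlies the dual canonical basis \cite{Nak,KQ}.

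We show that the theta basis is seen by the \emph{quantum} product. Let $g=g^+-g^-$ with $g^\pm\in\N^n$, and let $M$ be the kernel of a general morphism between the injective representations with socles of dimensions $g^-$ and $g^+$. The variety $\Gr_e(M)$ is smooth and projective, and it carries tautological bundles $\U_i$. The Euler class of $\bigoplus\U_i^*$ has a natural lift $\hat c$ to the tautological quantum cohomology ring. The \emph{transverse cohomology} $\TH_e(M)$ is the direct factor of this ring on which $\hat c$ is invertible. Our main result (Theorem \ref{thm:main}) is that, for every acyclic quiver and every $g$,
$$\vartheta_g=\sum_e\dim\TH_e(M)\;y^ex^{g+Be},$$
and that $\TH_e(M)$ is a semisimple algebra. Unlike in \cite{Du}, what we select is a part of the cohomology and not a subset of the Grassmannian.

The main step holds for any skew-symmetrizable matrix $B$. Consider the monic polynomials $P_1(z),\dots,P_n(z)$ of degrees $e_1,\dots,e_n$ such that $z\prod P_i$ has simple roots and
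$$P_i\quad\text{divides}\quad z^{g_i^-}\prod_jP_j^{[-b_{ij}]_+}+q_i\,z^{g_i^+}\prod_jP_j^{[b_{ij}]_+}\qquad(1\le i\le n).$$
For generic $q$ there are finitely many such tuples. We prove that the coefficient of $y^ex^{g+Be}$ in $\vartheta_g$ is the number of those whose roots tend to $0$ with $q$ (Theorem \ref{thm:count}). Other limits of $q$ give the expansions in all the other chambers of the scattering diagram.

There are two further consequences. The quantum cohomology of $\Gr_e(M)$ is generically semisimple whenever $M$ is rigid (Corollary \ref{cor:rigid}). The same holds for the fine moduli spaces of stable representations of any acyclic quiver (Theorem \ref{thm:moduli}). By Dubrovin's conjecture \cite{Dub}, this is the quantum counterpart of the expected existence of full exceptional collections on these varieties. One Kronecker moduli space was treated by Meng \cite{Me}.

Several ideas come from earlier work. The equations above are the Bethe equations of a quiver gauge theory \cite{NS}. Their resemblance to exchange relations was exploited by Benini, Park and Zhao \cite{BPZ}, and they govern the quantum cohomology of Fano quiver flag varieties \cite{GK}. The closest precedent for Theorem \ref{thm:count} is due to Keel and Yu \cite{KY}, following \cite{GPS}. They construct theta functions by counting non-archimedean curves in smooth affine log Calabi--Yau varieties. Our solutions can be viewed as such curves, and Lemma \ref{lem:rigid} and Proposition \ref{prop:glue} are analogues of their smoothness and gluing theorems. Our proofs are elementary and need no smoothness, affineness or skew-symmetry assumption. The link with Gromov--Witten theory uses known mirror theorems, which we state where they are needed.

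Section \ref{sec:background} fixes the notation. Section \ref{sec:solutions} studies the polynomial solutions, and Section \ref{sec:count} shows that theta functions count them. The geometric realization is proved in Section \ref{sec:geom} and the semisimplicity results in Section \ref{sec:semisimple}. Section \ref{sec:examples} works out the case of quivers with two vertices.

\section{Background, notations and terminology}\label{sec:background}

We write $\one_i$ for the standard basis of $\Z^n$, $[b]_+=\max(b,0)$, and $|e|=\sum e_i$.

\subsection{Theta functions}

Let $B=(b_{ij})$ be an $n\times n$ integer matrix with $d_ib_{ij}=-d_jb_{ji}$ for some positive integers $d_i$. Put $(\nu,m)=\sum d_i\nu_im_i$, so that $(\nu,B\nu)=0$. We use principal coefficients and set $\hat y^e=y^ex^{Be}$ and $\hat y_i=\hat y^{\one_i}$. For $k\ge1$, let
$$\mathcal T_k=\Z[x_1^{\pm1},\dots,x_n^{\pm1}][y_1,\dots,y_n]/(y)^{k+1},$$
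and let $\mathcal H_k$ be the arrangement of the hyperplanes $\nu^\perp\subset\R^n$ with $\nu\in\N^n$ and $0<|\nu|\le k$.

A \emph{wall} is a rational polyhedral cone $\mathfrak d$ spanning $\nu^\perp$, for a primitive $\nu\in\N^n$, together with a series $f$ in $\hat y^\nu$ with constant term $1$. It is \emph{outgoing} if $B\nu\notin\mathfrak d$. Let $\nu^\circ$ be the primitive integral form that is a positive multiple of $(\nu,\cdot)$. Crossing the wall from $\nu^\circ>0$ to $\nu^\circ<0$ fixes the $y_i$ and acts by
\begin{equation}\label{eq:cross}
x^m\longmapsto x^mf^{\nu^\circ(m)}.
\end{equation}
A collection of walls is \emph{consistent} if generic loops act trivially. We use the following facts from \cite[Theorems 1.12, 1.21, 3.5, 4.9 and Proposition 0.14]{GHKK}.

\begin{enumerate}
\item[(T1)] Up to equivalence, there is a unique consistent collection made of the walls $(\one_i^\perp,1+\hat y_i)$ and of outgoing walls. The same is true modulo $(y)^{k+1}$. This is the \emph{cluster scattering diagram}.
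\item[(T2)] For $g\in\Z^n$ and generic $\theta\in\R^n$, the sum over broken lines $\vartheta_{g,\theta}$ is $x^g$ times a series in $\hat y$ with constant term $1$. When $\theta$ moves, it changes by the automorphisms \eqref{eq:cross}. If $0<|e|\le k$ and the ray $\theta+\R_{\ge0}(g+Be)$ misses $\mathcal H_k$, then its coefficient of $x^g\hat y^e$ is zero, because the last bend of a broken line would lie on this ray.
\item[(T3)] Write $\vartheta_g=\vartheta_{g,\theta}$ for $\theta\in\R_{>0}^n$. A cluster monomial with $g$-vector $g$ equals $\vartheta_g$. If $B$ is acyclic, the $\vartheta_g$ form a basis of the cluster algebra over $\Z[y^{\pm1}]$.
\end{enumerate}

\subsection{Quiver Grassmannians}\label{ssec:gr}

For an acyclic quiver $Q$ with vertices $1,\dots,n$, put $b_{ij}=\#\{j\to i\}-\#\{i\to j\}$ and $d_i=1$. Representations are over $\C$. For $p\in\N^n$, let $E(p)$ be the injective representation with socle of dimension $p$.

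Let $g^\pm\in\N^n$ and $g=g^+-g^-$. The variety $Y=\Gr_e(E(g^-))$ is the moduli space of representations $U$ of dimension $e$ with framings $U_i\to\C^{g_i^-}$ such that all the maps $U_i\to\C^{g_i^-}\oplus\bigoplus_{i\to j}U_j$ are injective. If it is not empty, it is a tower of Grassmann bundles \cite{Re}.

A morphism $E(g^-)\to E(g^+)$ with kernel $M$ gives a section of $\mathcal E=\bigoplus_i(\U_i^*)^{\oplus g_i^+}$ whose zero locus is $\Gr_e(M)$. These sections generate $\mathcal E$, since $E(g^+)$ is injective. A general one is therefore transverse to the zero section, and $Z=\Gr_e(M)$ is then smooth. We denote the inclusion by $\iota:Z\to Y$ and put $H_\taut(Z)=\iota^*H^*(Y,\C)$.

Every rigid $M$ arises in this way from its injective resolution, because rigidity is an open condition and a rigid representation is determined by its dimension vector. In this case
$$x^g\sum_e\chi(\Gr_e(M))\,\hat y^e$$
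is the cluster monomial with $g$-vector $g$ \cite{CK,DWZ}, and $\Gr_e(M)$ has no odd cohomology \cite{Nak,CEFR}.

\subsection{Quantum cohomology}

For a smooth projective variety $Z$, let $*_\tau$ be the big quantum product at $\tau\in H^{\rm even}(Z)$. It is \emph{generically semisimple} if its discriminant is a non-zero series in $\tau$ and the Novikov variables. It suffices for this that one specialization be semisimple.

Let $\S_\tau=1+O(\hbar^{-1})$ be the inverse of Givental's fundamental solution. It satisfies
\begin{equation}\label{eq:S}
\hbar\,\partial_\alpha\S_\tau=\S_\tau\circ(\alpha\,*_\tau),\qquad(p+\hbar\,\partial^p)\,\S_\tau=\S_\tau\circ(p\,*_\tau).
\end{equation}
Here $\partial_\alpha$ differentiates $\tau$ in the direction $\alpha$, $p$ is a divisor class, and $\partial^p$ multiplies the Novikov monomial of a curve by its $p$-degree.

A series in the Novikov variables and in other formal parameters \emph{lies on the Givental cone} if it equals $\S_\tau(\Upsilon)$, where $\tau$ has constant term $0$, and $\Upsilon$ has constant term $1$ and coefficients polynomial in $\hbar$. The series $\tau$ and $\Upsilon$ are then unique.

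\section{Transverse solutions of the exchange relations}\label{sec:solutions}

In this section and the next, $B$ is any skew-symmetrizable matrix.

\subsection{Definition and rigidity}

Let $\F=\C(q_1,\dots,q_n,u)$, and let $L$ be an algebraically closed extension of $\F$. A \emph{source} is a pair $(g,h)$ of vectors in $\Z^n$, which we identify with the tuple of functions $\rho_i=z^{g_i}(z-u)^{h_i}$. We write $g$ for the source $(g,0)$. The second point $u$ is only needed to multiply theta functions. For a tuple $P=(P_i)$ of monic polynomials in $L[z]$, of degrees $e=(e_i)$, put
$$\phi_i=q_i\,\rho_i\prod_jP_j^{b_{ij}}.$$

\begin{defi}
The tuple $P$ is a \emph{transverse solution}, or simply a \emph{solution}, if $z(z-u)\prod_iP_i$ has simple roots and $\phi_i(a)=-1$ for every $i$ and every root $a$ of $P_i$.
\end{defi}

For a root $a$ of $P_i$ we write $i(a)=i$. The \emph{charge} of a set of roots is the sum of the corresponding vectors $\one_{i(a)}$. We extend the derivations $\partial_l=q_l\,\partial/\partial q_l$ from $\F$ to $L$, and let them act on $L(z)$ with $\partial_lz=0$.

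\begin{lem}\label{lem:rigid}
Assume that, for every $i$, no root of $P_i$ is a zero or a pole of $\rho_i$, or a root of some $P_j$ with $b_{ij}\ne0$. Assume also that $(1+\phi_i)/P_i$ is regular at the roots of $P_i$. Then:
\begin{enumerate}
\item[(a)] $P$ is a transverse solution;
\item[(b)] $P$ is an isolated reduced point of the $L$-scheme defined by these conditions;
\item[(c)] $\det(\partial_l\log\phi_i)=1$.
\end{enumerate}
\end{lem}

\begin{proof}
On $\P^1_L$, let $\mathcal P=\bigoplus_jP_j^{-1}\O/\O$, a sheaf supported at the roots. Let $\mathcal W$ be the sheaf of pairs $(v,\pi)$, where $v\in L(z)^n$, $\pi$ is a section of $\mathcal P$, and $v-B\pi$ is regular. It is an extension of $\mathcal P$ by $\O^n$. By assumption, $v_i$ is regular and $\phi_i$ is invertible at the roots of $P_i$. So there is a morphism
$$\mathcal W\to\bigoplus_i\O/P_i,\qquad(v,\pi)\mapsto\big(\phi_iv_i-(1+\phi_i)\pi_i\big)_i,$$
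and it is already surjective on $\O^n$. Its kernel $\mathcal V$ therefore surjects onto $\mathcal P$. Moreover $\mathcal V$ and $\O^n$ have the same colength in $\mathcal W$ at each point, so $\chi(\mathcal V)=n$.

Let $\delta$ be a first order deformation of $(q,P)$ which fixes $u$ and preserves the conditions. Then $\delta((1+\phi_i)/P_i)$ is regular at the roots of $P_i$. This says that $(\delta\log\phi,\delta\log P)$ is a global section of $\mathcal V$. Its value at $\infty$ is $\delta\log q$.

The deformations $\partial_1,\dots,\partial_n$ thus give a morphism $\O^n\to\mathcal V$ which is an isomorphism at $\infty$. It is injective, and its cokernel is a torsion sheaf with $\chi=0$. Hence it is an isomorphism, and comparing colengths shows that $\det(\partial_l\log\phi_i)$ has no zero or pole. This proves (c). A section of $\mathcal V$ vanishing at $\infty$ is zero, so $\delta q=0$ forces $\delta P=0$. This proves (b).

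Finally, let $a$ be a root, of multiplicity $\mu_j$ in $P_j$. The stalk $\mathcal P_a$ has length $\sum\mu_j$. It is generated by the principal parts of the $\partial_l\log P$, which are
$$-\partial_l(a)\,\big(\mu_j/(z-a)\big)_j.$$
These generate a module of length at most one. So $\sum\mu_j=1$ and some $\partial_l(a)$ is non-zero. In particular $a\neq0,u$, and (a) follows.
\end{proof}

Thus there are finitely many solutions of a given source and degree, and they are algebraic over $\F$.

\subsection{Valuations of the roots}

For $w=(\theta,s)\in\R^n\times\R$, let $\val$ be the monomial valuation on $\F$ with $\val q_i=\theta_i$ and $\val u=s$, extended to $\overline\F$. Fix a source and a degree $e$. Each solution, with an ordering of the roots of each $P_i$, gives a vector of valuations in $\R^{|e|}$.

\begin{lem}\label{lem:cont}
The multiset of these vectors depends only on $w$, and it is continuous in $w$.
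\end{lem}

\begin{proof}
For integers $\ell=(\ell_a)$, the product of the polynomials $T-\prod_aa^{\ell_a}$ over all ordered solutions lies in $\F[T]$. The valuations of its non-zero coefficients are continuous in $w$, hence so is its Newton polygon. So the image of our multiset under any integral linear form depends only on $w$, and continuously. In particular the multiset is locally bounded. A finite multiset is determined by these images, and the lemma follows.
\end{proof}

\begin{lem}\label{lem:balance}
Let $a$ be a root of a solution. Let $t\ge\val a$ be a real number, with $t\ge\val(a-u)$ if $h\ne0$. Then the charge $\nu$ of $C=\{b:\val(b-a)>t\}$ is orthogonal to
$$\theta+\val(a)\,g+\val(a-u)\,h+B\sum_c\min\big(t,\val(a-c)\big)\one_{i(c)},$$
where $c$ runs over all the roots.
\end{lem}

\begin{proof}
We have $\prod_{b\in C}\phi_{i(b)}(b)^{d_{i(b)}}=\pm1$. The factors $b-c$ with $b,c\in C$ cancel up to sign, because $d_ib_{ij}=-d_jb_{ji}$. The valuations of the other factors do not change when $b$ is replaced by $a$. Take valuations and add $t(\nu,B\nu)=0$.
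\end{proof}

Call a solution \emph{small} if all its roots have positive valuation. Let $N_e(g,h;w)$ be the number of small solutions of degree $e$, and put
$$\Theta_{g,h}(w)=x^{g+h}\sum_eN_e(g,h;w)\,\hat y^e.$$
When $h=0$ these do not depend on $s$, and we write $N_e(g;\theta)$ and $\Theta_g(\theta)$.

\begin{corol}\label{cor:chamber}
For $s>0$ and $\theta$ outside $\mathcal H_k$, the class of $\Theta_{g,h}(w)$ in $\mathcal T_k$ depends only on the chamber of $\mathcal H_k$ containing $\theta$.
\end{corol}

\begin{proof}
By Lemma \ref{lem:cont}, the count can only change at a point where some solution has all its valuations non-negative and one of them zero. Lemma \ref{lem:balance} with $t=0$ then puts $\theta$ on $\mathcal H_k$.
\end{proof}

\subsection{Gluing}

Call $w$ \emph{generic} if its coordinates are linearly independent over $\Q$. For such $w$, let $\K$ be the field of series $\sum c_{\alpha,\beta}q^\alpha u^\beta$, with complex coefficients and rational exponents, in which the valuations of the terms tend to $+\infty$. It is complete and algebraically closed, and the $\partial_l$ act on it termwise.

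Fix $r\ne s$ in its value group. Call $a\in\K$ \emph{inner} if $\val a>r$ and \emph{outer} if $\val a<r$. Write $\rho=\rho^+\rho^-$, where $\rho^+$ collects the inner zeros and poles. Let $P$ be a solution with no root of valuation $r$. Factor it likewise as $P^+P^-$, with degrees $e^\pm$, and put $m=\deg\rho^++Be^+$. Let $\lambda_i=c_iq^{\alpha_i}u^{\beta_i}$ be the leading term of
$$q_i\,\rho_i^-(0)\prod_jP_j^-(0)^{b_{ij}}.$$
We call $(e^+,e^-,\lambda)$ the \emph{type} of $P$.

\begin{prop}\label{prop:glue}
\begin{enumerate}
\item[(a)] The vectors $\alpha_1,\dots,\alpha_n$ form a basis of $\Q^n$.
\item[(b)] Fix a triple $(e^+,e^-,\lambda)$ with this property. Then the solutions of this type are in bijection with $\mathcal S^+\times\mathcal S^-$, where:
\begin{itemize}
\item $\mathcal S^+$ is the set of solutions of source $\rho^+$ and degree $e^+$, with $q$ replaced by $\lambda$, whose roots are all inner;
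\item $\mathcal S^-$ is the set of solutions of source $z^m\rho^-$ and type $(0,e^-,\lambda)$.
\end{itemize}
The bijection preserves $\val a$ and $\val(a-u)$ for each root $a$.
\end{enumerate}
\end{prop}

By (a), substituting $\lambda$ for $q$ embeds $\F$ in $\K$ and induces the monomial valuation of $(\val\lambda,s)$. So $\mathcal S^+$ is counted at that point.

\begin{proof}
Let $\O$ be the completion of $\K[z^{\pm1}]$ for the monomial valuation with $\val z=r$, and let $\mathfrak m$ be the set of its elements of positive valuation. Let $\O_+$ and $\O_-$ be the subrings of series in $z$ and in $z^{-1}$. Put $\mathfrak m_+=\mathfrak m\cap\O_+$ and $\mathfrak m_-=\mathfrak m\cap z^{-1}\O_-$, so that $\mathfrak m=\mathfrak m_+\oplus\mathfrak m_-$. We have
\begin{equation}\label{eq:lead}
\phi_i\in\lambda_iz^{m_i}(1+\mathfrak m).
\end{equation}
Since $\partial_l$ preserves $\mathfrak m$, we get $\partial_l\log\phi_i\equiv\alpha_{il}$ modulo $\mathfrak m$. Now (a) follows from Lemma \ref{lem:rigid}(c).

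\emph{Three groups.} For $f\in\mathfrak m^n$, let $\sigma_f$ be the continuous endomorphism of $\O$ which fixes the powers of $z$ and $u$ and sends $q^\alpha$ to $q^\alpha\exp(\alpha\cdot f)$. For $F\in\O$ we have
\begin{equation}\label{eq:est}
\val(\sigma_fF-\sigma_{f'}F)\ge\val F+\val(f-f'),\qquad\sigma_f\sigma_{f'}=\sigma_{f+\sigma_ff'}.
\end{equation}
So the $\sigma_f$ are automorphisms and form a group $G$. Those with $f\in\mathfrak m_\pm^n$ form subgroups $G_\pm$ preserving $\O_\pm$, and $G_+\cap G_-=1$.

We have $G=G_-G_+$. Indeed, $\sigma_f=\sigma_{f_-}\sigma_{f_+}$ means
$$f_-+f_+=f-(\sigma_{f_-}f_+-f_+).$$
By \eqref{eq:est}, the right-hand side is a contraction on the pairs $(f_-,f_+)$ of valuation at least $\val f$. By (a), the group $G$ acts simply transitively on the tuples satisfying \eqref{eq:lead}.

\emph{Local data.} An \emph{inner datum} consists of monic polynomials $P_i^+$ of degrees $e_i^+$, with distinct inner roots different from $0$ and $u$, together with functions
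$$\phi_i^+\in\lambda_i\,\rho_i^+\prod_j(P_j^+)^{b_{ij}}\,(1+\mathfrak m_+)$$
such that $\phi_i^+=-1$ at the roots of $P_i^+$. An \emph{outer datum} is defined in the same way, with outer roots and with functions
$$\phi_i^-\in q_i\,z^{m_i}\rho_i^-\prod_j(P_j^-)^{b_{ij}}\,(1+\mathfrak m_-)$$
which are required to satisfy \eqref{eq:lead}. Inner data satisfy \eqref{eq:lead} automatically.

Let $\sigma\in G_+$ and let $a$ be inner. Weierstrass preparation gives
$$\sigma(z-a)\in(z-a')(1+\mathfrak m_+)$$
for a unique inner $a'$. The same holds for $\sigma\in G_-$ and outer $a$, with $\mathfrak m_-$ in place of $\mathfrak m_+$; one applies preparation to $z^{-1}-a^{-1}$. In both cases $a'$ is the value of $\sigma(a)$ at $z=a'$. As $\sigma$ fixes $u$, \eqref{eq:est} shows that $\val a$ and $\val(a-u)$ are preserved. The condition $\phi_i^\pm(a)=-1$ says that $1+\phi_i^\pm$ vanishes at a maximal ideal of $\O_\pm$, so it is transported by $\sigma$. Hence $G_+$ acts on inner data and $G_-$ acts on outer data.

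\emph{Matching.} A solution of the given type yields a pair of data with $\phi^+=\phi^-$. Conversely, suppose that $\phi^+=\phi^-$, and let $\phi$ be the tuple attached to $P=P^+P^-$. Then
$$\phi^+_i/\phi_i\in(1+\mathfrak m_+)\cap(1+\mathfrak m_-)=\{1\},$$
so $P$ is a solution. Now take any pair of data. There is a unique $\sigma\in G$ with $\sigma\phi^+=\phi^-$, and it is uniquely of the form $\sigma_-^{-1}\sigma_+$ with $\sigma_\pm\in G_\pm$. So each $G_+\times G_-$-orbit contains exactly one pair with $\phi^+=\phi^-$. This gives a bijection
$$\{\text{solutions of type }(e^+,e^-,\lambda)\}\simeq\{\text{inner data}\}/G_+\times\{\text{outer data}\}/G_-.$$

Apply this with $e^-=0$, $\rho^-=1$ and $\lambda$ in place of $q$. The outer data then form a single orbit, so the first factor is $\mathcal S^+$. Apply it with $e^+=0$ and $\rho^+=z^m$. The inner data then form a single orbit, so the second factor is $\mathcal S^-$.
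\end{proof}

\section{Theta functions count transverse solutions}\label{sec:count}

We fix $k$ and compute in $\mathcal T_k$. Each proof below involves finitely many sources and degrees.

\subsection{Products}

\begin{prop}\label{prop:product}
For $s>0$ and $\theta$ outside $\mathcal H_k$, we have $\Theta_{g,h}(w)=\Theta_g(\theta)\,\Theta_h(\theta)$.
\end{prop}

\begin{proof}
By Corollary \ref{cor:chamber}, we may take $w$ generic and $s$ very small compared with the distance from $\theta$ to $\mathcal H_k$. Lemma \ref{lem:balance}, applied with $t=s$ and with $t=2s$, then shows two things.
\begin{itemize}
\item Each root $a$ of a small solution satisfies $\val a>s$ or $\val(a-u)>s$.
\item For a source of the form $(g',0)$, each root of a small solution has valuation greater than $2s$. This remains true if $\theta$ is moved by $O(s)$.
\end{itemize}

Choose $r\in(s,2s)$ so close to $s$ that no $\val a$ or $\val(a-u)$ lies in $(s,r]$. We apply Proposition \ref{prop:glue} to the small solutions of source $(g,h)$. Their outer roots have valuation $s$, so $\val\lambda=\theta+s(h+Be^-)$. Hence $|\mathcal S^+|=N_{e^+}(g;\theta)$.

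It remains to count the solutions of source $(m,h)$ and degree $e^-$ whose roots all satisfy $\val(a-u)>r$. Substitute $z+u$ for $z$, and then $-u$ for $u$. They become the solutions of source $(h,m)$ with only inner roots. By Proposition \ref{prop:glue} again, their number is $N_{e^-}(h;\theta+sm)=N_{e^-}(h;\theta)$. Summing over $e^++e^-=e$ gives the result.
\end{proof}

\subsection{Crossing a wall}

Let $\mathfrak d\subset\nu^\perp$ be a closed face of $\mathcal H_k$ of codimension one, with $\nu\in\N^n$ primitive. Let $\Theta^+_{g,h}$ and $\Theta^-_{g,h}$ be the values of $\Theta_{g,h}$ in the adjacent chambers, on which $(\nu,\cdot)$ is respectively positive and negative.

\begin{prop}\label{prop:wall}
There is a polynomial $f_{\mathfrak d}$ in $\hat y^\nu$, with constant term $1$, such that the automorphism \eqref{eq:cross} sends $\Theta_g^+$ to $\Theta_g^-$ for all $g$. If $B\nu\in\mathfrak d$, then $f_{\mathfrak d}=1+\hat y_i$ when $\nu=\one_i$, and $f_{\mathfrak d}=1$ when $\nu$ is not a basis vector.
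\end{prop}

\begin{proof}
Let $\theta_0$ lie in the relative interior of $\mathfrak d$, and put $w_0=(\theta_0,1)$. For $m\in\Z^n$, let $f_m\in\mathcal T_k$ be the generating series in $\hat y$ of the solutions of source $m$ whose roots all have valuation $0$ at $w_0$.

Take a generic $w=(\theta,s)$ very close to $w_0$. By Lemma \ref{lem:cont}, $f_m$ also counts the solutions whose roots all have valuation close to $0$ at $w$. Consider one of them. The sets $\{b:\val(b-a)>\val a\}$ partition its roots, and the valuation is constant on each set. By Lemma \ref{lem:balance} with $t=\val a$, the charge of each set is orthogonal to a point close to $\theta_0$. It is therefore a multiple of $\nu$. As $(\nu,B\nu)=0$, the same lemma then gives
$$(\nu,\theta)+\val(a)\,(\nu,m)=0$$
for every root $a$. Hence $f_m$ is a polynomial in $\hat y^\nu$, and $f_m=1$ if $(\nu,m)=0$. The non-trivial solutions counted by $f_m$ are small at $w$ exactly when $(\nu,\theta)$ and $(\nu,m)$ have opposite signs. Accordingly, define $\Z[y]$-linear bijections $W_\pm$ of $\mathcal T_k$ by
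$$W_\pm(x^m)=\begin{cases}x^mf_m&\text{if }\pm(\nu,m)<0,\\x^m&\text{otherwise.}\end{cases}$$

Now let $(g,h)$ be any source. Choose $0<r<1$ smaller than all the positive valuations of roots at $w_0$, and take $w$ close enough to $w_0$. Apply Proposition \ref{prop:glue} to the solutions that are small at $w$. Their outer roots have valuation close to $0$, so $\val\lambda$ is close to $\theta_0$. Lemma \ref{lem:cont} gives $|\mathcal S^+|=N_{e^+}(g,h;w_0)$. The outer factors, summed over $\lambda$, are the small solutions described in the previous paragraph. Therefore
$$\Theta^\pm_{g,h}=W_\pm\big(\Theta_{g,h}(w_0)\big).$$

So $T=W_-W_+^{-1}$ sends $\Theta^+_{g,h}$ to $\Theta^-_{g,h}$ for all $g$ and $h$. Since $\Theta_g^+\equiv x^g$ modulo $(y)$, the $\Theta_g^+$ span $\mathcal T_k$ over $\Z[y]$. By Proposition \ref{prop:product}, $T$ is a ring automorphism. For $(\nu,m)\ge0$ we have $T(x^m)=x^mf_m$, and $T$ fixes $x^m$ when $(\nu,m)=0$. Hence $T$ has the form \eqref{eq:cross}, where $f_{\mathfrak d}=f_m$ for any $m$ with $\nu^\circ(m)=1$.

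Assume finally that $B\nu\in\mathfrak d$. Then the ray $\theta_0+\R_{\ge0}B\nu$ stays in the relative interior of $\mathfrak d$. Let $a$ be a root of a solution counted by $f_m$, and work at $w_0$. For $t\ge0$, let $\nu_t$ be the charge of $\{b:\val(b-a)>t\}$. Lemma \ref{lem:balance} says that $\nu_t$ is orthogonal to
$$\theta_0+B\int_0^t\nu_{t'}\,dt'.$$
The function $t\mapsto\nu_t$ is a right-continuous step function. By induction on its steps, this point lies on the ray and $\nu_t$ is a multiple of $\nu$. For large $t$ we have $\nu_t=\one_{i(a)}$. So $f_m=1$ unless $\nu=\one_i$. In that case the solutions are the subsets of the set of roots of $q_iz^{m_i}=-1$, and $f_m=(1+\hat y_i)^{|m_i|}$.
\end{proof}

\subsection{The counting formula}

\begin{theorem}\label{thm:count}
For every skew-symmetrizable matrix $B$, every $g\in\Z^n$ and every generic $\theta\in\R^n$,
$$\vartheta_{g,\theta}=x^g\sum_{e\in\N^n}N_e(g;\theta)\,\hat y^e.$$
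\end{theorem}

\begin{proof}
The walls $(\mathfrak d,f_{\mathfrak d})$ are consistent modulo $(y)^{k+1}$, since a loop fixes all the $\Theta_g$. Add the walls $(\one_i^\perp,1+\hat y_i)$ and divide $f_{\mathfrak d}$ by $1+\hat y_i$ whenever $\mathfrak d\subset\one_i^\perp$. This gives an equivalent collection. By Proposition \ref{prop:wall}, its other non-trivial walls are outgoing. By (T1), it is the cluster scattering diagram.

Thus $\Theta_g(\theta)-\vartheta_{g,\theta}$ changes by the automorphisms \eqref{eq:cross} when $\theta$ moves. These are the identity modulo $(y)$. So if the difference is non-zero in $\mathcal T_k$, its terms of lowest degree in $y$ do not depend on $\theta$. Let $x^g\hat y^e$ occur among them. Then $e\ne0$.

Put $m=g+Be$. Adding a large multiple of $m$ to $\theta$, we may assume that $\theta+\R_{\ge0}m$ misses $\mathcal H_k$. By (T2), the coefficient of $x^g\hat y^e$ in $\vartheta_{g,\theta}$ is zero. If there were a small solution of degree $e$, we could apply Lemma \ref{lem:balance} to a root of least valuation $t$. This would put $\theta+tm$ on $\mathcal H_k$. So $N_e(g;\theta)=0$ as well, a contradiction.
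\end{proof}

\section{A geometrization of the theta basis}\label{sec:geom}

From now on $Q$ is an acyclic quiver. We keep the notation $g^\pm$, $M$, $e$, $Y$, $Z$ of Section \ref{ssec:gr}, with $M$ general.

\subsection{The ring of solutions}

Introduce variables $\xi_a$, with $e_i$ of them attached to the vertex $i=i(a)$. They stand for the Chern roots of $\U_i^*$. Let $W=\prod\mathfrak S_{e_i}$ and $\Lambda=\C[\xi]^W$. Put
$$P_i=\prod_{i(a)=i}(z-\xi_a),\qquad A_i=z^{g_i^-}\prod_{i\to j}P_j,\qquad C_i=z^{g_i^+}\prod_{j\to i}P_j,$$
$$c=\prod_a\xi_a,\qquad\Eu=\prod_a\xi_a^{g^+_{i(a)}}.$$
The \emph{relations} are the coefficients of the remainders of $A_i+q_iC_i$ modulo $P_i$. They lie in $\Lambda[q]$. Let $\mathfrak J$ be the ideal they generate in $\Lambda[[q]]$, and let $R=\Lambda[[q]]/\mathfrak J$.

The presentation of the cohomology of a Grassmann bundle shows that $R/(q)=H^*(Y)$. In particular $R$ is a finite $\C[[q]]$-module. The class $\Eu$ is the Euler class of $\mathcal E$.

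\begin{lem}\label{lem:reduced}
The scheme defined over $\overline\F$ by the relations and by $c\neq0$ is finite and reduced. Its points are the transverse solutions of source $g$ and degree $e$. If $g^+=0$, the condition $c\ne0$ is automatic.
\end{lem}

\begin{proof}
Take a point of the scheme defined by the relations, and assume that $c\ne0$ or $g^+=0$. Let $a$ be a root of $P_i$. Then $A_i(a)=-q_iC_i(a)$. If both sides vanish, there is an arrow $j\to i$ with $P_j(a)=0$. But then $A_j(a)=0$, and we can repeat the argument at $j$ indefinitely. This is impossible because $Q$ is acyclic. So $A_i(a)C_i(a)\ne0$, and Lemma \ref{lem:rigid} applies to $\phi_i=q_iC_i/A_i$.
\end{proof}

Fix a generic $w$ with $\theta\in\R_{>0}^n$, so that $\C[[q]]\subset\K$. The homogeneous elements of positive degree of $\Lambda$ are nilpotent in $R/(q)$. Hence the $\K$-points of $R$ over $\C[[q]]$ are the solutions of the relations whose roots all have positive valuation. Lemma \ref{lem:reduced} gives
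\begin{equation}\label{eq:Rloc}
R[c^{-1}]\otimes_{\C[[q]]}\K\simeq\K^{N_e(g;\theta)}.
\end{equation}

\subsection{Hypergeometric series}

For $k\in\Z$ and a linear form $\ell$, set
$$[\ell]_k=\prod_{j\le k}(\ell+j\hbar)\Big/\prod_{j\le0}(\ell+j\hbar).$$
For $\beta=(\beta_a)$ with entries in $\N$, put
\begin{equation}\label{eq:Ibeta}
I_\beta=\prod_a(\eta_{i(a)}q_{i(a)})^{\beta_a}\;\frac{\prod_a[\xi_a]_{\beta_a}^{g^+_{i(a)}}}{\prod_a[\xi_a]_{\beta_a}^{g^-_{i(a)}}\ \prod_{a\to b}[\xi_a-\xi_b]_{\beta_a-\beta_b}}.
\end{equation}
Here $\eta_i=-(-1)^{\sum_{j\to i}e_j}$, and the last product has one factor for each arrow $i(a)\to i(b)$. We expand $I_\beta$ in powers of $\xi$. Let $\Delta$ be the product of the Vandermonde determinants at the vertices, and let
$$\mathsf D=\Delta^{-1}\sum_{\sigma\in W}{\rm sgn}(\sigma)\,\sigma\;:\ \C[\xi]\to\Lambda.$$
For $f\in\Lambda[\hbar][[q]]$, define
$$I(f)=\Delta^{-1}\sum_\beta(f\Delta)(\xi+\beta\hbar)\,I_\beta\ \in\ H^*(Y)[\hbar^{\pm1}][[q]].$$
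Define $I'(f)$ in the same way, with $[\xi_a-\hbar]_{\beta_a}$ in place of $[\xi_a]_{\beta_a}$ in the numerator of \eqref{eq:Ibeta}. Since $\xi[\xi]_k=(\xi+k\hbar)[\xi-\hbar]_k$, we have
\begin{equation}\label{eq:serre}
\Eu\cup I(f)=I'(\Eu\cdot f).
\end{equation}
This is the identity underlying quantum Serre duality; compare \cite{IMM}.

\begin{lem}\label{lem:kernel}
The reductions modulo $\hbar$ of $\ker I$ and of $\ker I'$ are both equal to $\mathfrak J$.
\end{lem}

\begin{proof}
Fix $a$, with $i=i(a)$, and let $\one_a$ be the corresponding basis vector. Put
$$\mathsf A_a=A_i(\xi_a),\qquad\mathsf C_a=(\xi_a+\hbar)^{g_i^+}\prod_{j\to i}P_j(\xi_a).$$
From \eqref{eq:Ibeta} we get, for $\beta_a\ge1$,
\begin{equation}\label{eq:rec}
\mathsf A_a(\xi+\beta\hbar)\,I_\beta=-q_i\,\mathsf C_a\big(\xi+(\beta-\one_a)\hbar\big)\,I_{\beta-\one_a}.
\end{equation}
For $\beta_a=0$, the left-hand side is divisible by $A_i(\xi_a)$. It is then sent by $\mathsf D$ to zero in $H^*(Y)$, even after multiplication by a polynomial.

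By $W$-equivariance, $I(\mathsf DF)=\mathsf D\big(\sum_\beta F(\xi+\beta\hbar)I_\beta\big)$ for every polynomial $F$. Multiply \eqref{eq:rec} by $F(\xi+\beta\hbar)$ and sum over $\beta$. We find that $I$ kills
\begin{equation}\label{eq:kill}
\mathsf D\big(F\,\mathsf A_a+q_i\,F(\xi+\hbar\one_a)\,\mathsf C_a\big)\qquad\text{for all }F\in\C[\xi].
\end{equation}
Modulo $\hbar q_i$, this element is $\mathsf D\big(F\cdot(A_i+q_iC_i)(\xi_a)\big)$.

The $\Lambda$-module $\C[\xi]$ has a basis containing $1,\xi_a,\dots,\xi_a^{e_i-1}$, and the pairing $(F,F')\mapsto\mathsf D(FF')$ is perfect. So the elements \eqref{eq:kill} reduce modulo $\hbar$ to elements of $\mathfrak J$. Moreover, for each relation $\mathsf r$ at $i$ and each $f\in\Lambda$, one of them is congruent to $f\,\mathsf r$ modulo $\hbar q_i$.

Let $\mathcal N$ be the closed $\C[\hbar][[q]]$-span of the elements \eqref{eq:kill}. It reduces to $\mathfrak J$ modulo $\hbar$. Let $f_1,f_2,\dots\in\Lambda$ lift a basis of $H^*(Y)$. By successive approximation in $q$, the $f_j$ span the quotient of $\Lambda[\hbar][[q]]$ by $\mathcal N$. The $I(f_j)$ are linearly independent, since $I(f_j)\equiv f_j$ modulo $(q)$. Hence $\ker I=\mathcal N$.

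The proof for $I'$ is the same, with $\xi_a^{g_i^+}$ in place of $(\xi_a+\hbar)^{g_i^+}$ in $\mathsf C_a$.
\end{proof}

\subsection{Transverse cohomology}

We specialize the Novikov monomial of a curve $C\subset Z$ to
$$\prod_i\big((-1)^{e_i-1}\eta_iq_i\big)^{\int_Cc_1(\U_i^*)}.$$
For homogeneous $f_j\in\Lambda$ and formal parameters $t_j$, the series
$$\mathbb I(t)=I\big(e^{\sum t_jf_j/\hbar}\big)$$
is the big $I$-function of $Y$ twisted by $\mathcal E$ \cite{We}. The bundle $\mathcal E$ is globally generated. The torus rescaling the arrows and the framings has isolated fixed points on $Y$, because a path in $Q$ is determined by the set of its arrows. We can thus apply the mirror theorem of Ciocan-Fontanine and Kim \cite{CFK}, together with the quantum Lefschetz principle \cite{Co}. They give the following statement.

\begin{theorem}[\cite{CFK,We,Co}]\label{thm:mirror}
The series $\iota^*\mathbb I(t)$ lies on the Givental cone of $Z$. In the expression $\iota^*\mathbb I(t)=\S_{\tau(t)}(\Upsilon(t))$, both $\tau(t)$ and $\Upsilon(t)$ take values in $H_\taut(Z)$. This subspace is stable under $*_{\tau(t)}$ and $\S_{\tau(t)}$.
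\end{theorem}

Put $\tau=\tau(0)$, and let $QH$ be the ring $H_\taut(Z)[[q]]$ with the product $*=*_\tau$. The derivative of the mirror map defines a linear map $\kappa:\Lambda\to QH$, by
$$\kappa(f_j)=\frac{\partial\tau}{\partial t_j}\Big|_{t=0}.$$
It is a form of the quantum Kirwan map of \cite{Wo}.

\begin{prop}\label{prop:kappa}
The map $\kappa$ induces a surjective ring homomorphism $R\to QH$ whose kernel is annihilated by $\Eu$.
\end{prop}

\begin{proof}
Let $\Upsilon_0$ be the value of $\Upsilon$ at $t=0$ and $\hbar=0$. It is a unit of $QH$. Put $\Psi(f)=\S_\tau^{-1}\iota^*I(f)$. Differentiating Theorem \ref{thm:mirror} by means of \eqref{eq:S}, we see that $\Psi$ maps $\Lambda[\hbar][[q]]$ to $H_\taut(Z)[\hbar][[q]]$, and that
$$\Psi(f)\equiv\kappa(f)*\Upsilon_0\pmod\hbar.$$
This shows that $\kappa(f)$ depends only on $f$. Differentiating twice gives
$$\Psi(ff')\equiv\kappa(f)*\kappa(f')*\Upsilon_0\pmod\hbar,$$
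so $\kappa$ is a ring homomorphism. Modulo $(q)$, the map $\Psi$ is the restriction of classes to $Z$. Hence $\Psi$ and $\kappa$ are surjective. By Lemma \ref{lem:kernel}, $\kappa$ kills $\mathfrak J$.

Let $f\in\Lambda[[q]]$ satisfy $\kappa(f)=0$. Then $\Psi(f)=\hbar\Psi(f')$ for some $f'$, so $\iota^*I(f-\hbar f')=0$. Apply $\iota_*$, and use $\iota_*\iota^*=\Eu\,\cup$ together with \eqref{eq:serre}. We get $I'(\Eu\cdot(f-\hbar f'))=0$. By Lemma \ref{lem:kernel}, $\Eu\cdot f\in\mathfrak J$.
\end{proof}

\begin{defi}
Let $\hat c=\kappa(c)$. The \emph{transverse cohomology} $\TH_e(M)$ is the largest direct factor of $QH\otimes_{\C[[q]]}\K$ in which $\hat c$ is invertible. Equivalently, it is the image of quantum multiplication by a large power of $\hat c$.
\end{defi}

Modulo $(q)$, the class $\hat c$ is the Euler class of $\bigoplus\U_i^*$, which is nilpotent when $e\neq0$. So the transverse cohomology is not visible in the classical ring.

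\begin{theorem}\label{thm:main}
Let $Q$ be an acyclic quiver and $g=g^+-g^-\in\Z^n$. Let $M$ be the kernel of a general morphism $E(g^-)\to E(g^+)$. Then each $\TH_e(M)$ is a product of copies of $\K$, indexed by the small transverse solutions of degree $e$, and
$$\vartheta_g=\sum_{e\in\N^n}\dim_\K\TH_e(M)\;y^ex^{g+Be}.$$
\end{theorem}

\begin{proof}
The class $\Eu$ divides a power of $c$. By Proposition \ref{prop:kappa}, $\kappa$ therefore induces an isomorphism $R[c^{-1}]\simeq QH[\hat c^{-1}]$. After tensoring with $\K$, the right-hand side becomes $\TH_e(M)$. The result now follows from \eqref{eq:Rloc} and Theorem \ref{thm:count}.
\end{proof}

\section{Semisimplicity}\label{sec:semisimple}

\subsection{Rigid representations}

The transverse Grassmannian of a rigid representation is the whole Grassmannian \cite{Du}. Here is the analogous statement for transverse cohomology.

\begin{corol}\label{cor:rigid}
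Let $M$ be a rigid representation of an acyclic quiver. Then $\TH_e(M)=H^*(\Gr_e(M),\K)$ for all $e$. In particular, the quantum cohomology of $\Gr_e(M)$ is generically semisimple.
\end{corol}

\begin{proof}
By Section \ref{ssec:gr} and (T3), the coefficient of $x^g\hat y^e$ in $\vartheta_g$ is
$$\chi(\Gr_e(M))=\dim H^*(\Gr_e(M)).$$
By Theorem \ref{thm:main}, this is also the dimension of the semisimple factor $\TH_e(M)$.
\end{proof}

\subsection{Moduli of stable representations}

\begin{theorem}\label{thm:moduli}
Let $Q$ be an acyclic quiver, $e$ a dimension vector, and $\zeta\in\Z^n$. Assume that $\zeta\cdot e=0$ and that $\zeta\cdot\nu\ne0$ for $0\ne\nu\lneqq e$. If the moduli space $\mathcal M$ of $\zeta$-stable representations of dimension $e$ is not empty, then its quantum cohomology is generically semisimple.
\end{theorem}

\begin{proof}
\emph{Reduction.} We may assume that all $e_i>0$. Attach to each vertex $i$ a chain of new vertices, oriented towards $i$, with dimensions $1,2,\dots,e_i-1$. On the enlarged quiver, take $g^-=\one_1$ and $g^+=0$. Let $\varepsilon>0$ be small. Choose a generic $\theta$ which is very close to $\zeta_i+\varepsilon$ at the old vertices, and positive but much smaller than $\varepsilon$ at the new ones.

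In this proof, $Y$ denotes the moduli space of $\theta$-stable framed representations. Stability means that non-zero quotients have $\theta\cdot\dim>0$, and that non-zero subrepresentations killed by the framing have $\theta\cdot\dim<0$. For our $\theta$, it says that the old part is $\zeta$-stable, that the framing is non-zero, and that the maps in the chains are injective.

So $Y$ is a tower of projective bundles over $\mathcal M$; compare \cite{ER}. A projective bundle has generically semisimple quantum cohomology if and only if its base does \cite{IK}. It thus suffices to treat $Y$.

Let $Y^{\rm ab}$ be the toric variety obtained by taking the quotient by the maximal torus instead of $\prod GL_{e_i}$. The ring $H^*(Y)$ is a quotient of $\Lambda$, and multiplication by $\Delta$ identifies it with the $W$-anti-invariant part of $H^*(Y^{\rm ab})$ \cite{ES}. The chains provide full flags, so $H^*(Y)$ is generated by the classes $p_i=c_1(\U_i^*)$.

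\emph{The $I$-function.} Define $I(f)$ as before, but summing over all integral $\beta$. The class $I_\beta$ vanishes on $Y^{\rm ab}$ unless $\beta$ is effective. We complete with respect to the valuation $\val q_i=\theta_i$, so that the scalars are extended to $\K$.

The series $I(1)$ is the small $I$-function of $Y$ \cite{We}. By Zhou's theorem \cite{Zh}, the small $I$-functions of $Y$ and $Y^{\rm ab}$ lie on the respective Givental cones. Write $I(1)=\S_\tau(\Upsilon)$. Let $\mathcal L$ be the image under $\S_\tau$ of the series whose coefficients lie in $H^*(Y)[\hbar]$.

By \eqref{eq:S}, the operator $p_i+\hbar\,\partial_i$ preserves $\mathcal L$. On $\mathcal L/\hbar\mathcal L$, it acts as quantum multiplication by $\tilde p_i=p_i+\partial_i\tau$. It sends $I(f)$ to $I(p_if)$. So $I(f)\in\mathcal L$ when $f$ is a polynomial in the $p_i$.

We claim that $I(f)\in\mathcal L$ for all $f\in\Lambda$. Apply the same argument to $Y^{\rm ab}$, with its own Novikov variables. It shows that all the series $\sum_\beta F(\xi+\beta\hbar)I_\beta$, for $F\in\C[\xi]$, lie in the analogous module. By Nakayama's lemma, they are combinations of those attached to any polynomials $F_j$ lifting a basis of $H^*(Y^{\rm ab})$, with coefficients involving no negative power of $\hbar$. We can choose each $F_j$ either to be killed by $\mathsf D$, or to be $\Delta$ times a polynomial in the $p_i$. Take $F=f\Delta$, specialize the Novikov variables, and antisymmetrize. The claim follows.

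\emph{Conclusion.} The recursion \eqref{eq:rec} now holds for all $\beta$, so $I$ kills the elements \eqref{eq:kill}. By the claim, $I(f)\in\hbar\mathcal L$ for every $f$ in the ideal of $\Lambda[q]$ generated by the relations.

Since $g^+=0$, Lemma \ref{lem:reduced} shows that the relations define a finite reduced scheme over $\C(q)$. Hence this ideal contains $\mu_i(p_i)$ for some non-zero $\mu_i\in\C[q][T]$ without multiple roots. Therefore
$$\mu_i(\tilde p_i)*\Upsilon|_{\hbar=0}=0.$$
As $\Upsilon|_{\hbar=0}$ is a unit, $\tilde p_i$ is a semisimple element of $(H^*(Y,\K),*_\tau)$. The $\tilde p_i$ generate this commutative algebra, because the $p_i$ generate $H^*(Y)$. So the algebra is semisimple.
\end{proof}

\section{Examples}\label{sec:examples}

\subsection{Quivers with two vertices}

Let $Q$ have $b\ge2$ arrows from $1$ to $2$. Take $g=(g_1,-g_2)$ with $g_1,g_2>0$, and $e=(1,1)$. Then $\Gr_e(M)$ is the intersection of $g_1$ general divisors of bidegree $(1,1)$ in $\P^{g_2-1}\times\P^{b-1}$. A solution is a pair of distinct non-zero roots with
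$$q_1a_1^{g_1}=-(a_1-a_2)^b,\qquad a_2^{g_2}=-q_2(a_2-a_1)^b.$$
Take $\theta_2\gg\theta_1>0$. Exactly one of $a_1$, $a_2$, $a_1-a_2$ has larger valuation than the other two, and in each case the equations are binomial to leading order. The numbers of small solutions are:
\begin{itemize}
\item $g_2(b-g_1)$ in the case of $a_2$, provided that $b>g_1$;
\item $g_1(g_2-b)$ in the case of $a_1$, provided that $g_2>b>g_1$;
\item $b(g_2-g_1)$ in the case of $a_1-a_2$, provided that $g_2>g_1\ge b$.
\end{itemize}
In total,
$$\dim\TH_{(1,1)}(M)=\min(b,g_2)\,\big[\max(b,g_2)-g_1\big]_+.$$
Some values are listed below.
$$\begin{array}{|c|c|l||c|c|c|}
\hline
b&g&\Gr_{(1,1)}(M)&\chi&\dim H_\taut&\dim\TH\\
\hline
2&(1,-1)&\text{a point}&1&1&1\\
2&(l,-l),\ l\ge2&l\text{ points}&l&1&0\\
3&(1,-2)&\P^2\text{ blown up at a point}&4&4&4\\
3&(3,-4)&\text{a cubic surface}&9&4&3\\
4&(4,-3)&\text{a plane quartic}&-4&2&0\\
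\hline
\end{array}$$
In the third row $M$ is rigid, as in Corollary \ref{cor:rigid}. The last row shows that the Euler characteristic can be negative in wild type, whereas the theta coefficient is always a dimension.

\subsection{The Kronecker quiver}

Let $b=2$ and $g=(2,-2)$, and set $y=1$. Then $M$ is the sum of two non-isomorphic representations of dimension $\delta=(1,1)$. Let $X_\delta$ be their common character. The only Grassmannian for which the last three columns differ is $\Gr_{(1,1)}(M)$, which consists of two points. The whole cohomology, its tautological part and its transverse part therefore give, respectively,
$$X_\delta^2,\qquad X_\delta^2-1,\qquad X_\delta^2-2.$$
These are the elements of denominator $2\delta$ in the three bases $\mathcal G(Q)$, $\mathcal C(Q)$ and $\mathcal B(Q)$ of \cite{Du}. The dimension vector $(1,1)$, which disappears here, is also the one removed by the transverse quiver Grassmannian in \cite[Section 6.1]{Du}.

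\begin{thebibliography}{GHKK}

\bibitem[BPZ]{BPZ} F. Benini, D. S. Park and P. Zhao, \emph{Cluster algebras from dualities of 2d $\mathcal N=(2,2)$ quiver gauge theories}, Comm. Math. Phys. 340 (2015).

\bibitem[Br]{Br} T. Bridgeland, \emph{Scattering diagrams, Hall algebras and stability conditions}, Algebr. Geom. 4 (2017).

\bibitem[CC]{CC} P. Caldero and F. Chapoton, \emph{Cluster algebras as Hall algebras of quiver representations}, Comment. Math. Helv. 81 (2006).

\bibitem[CK]{CK} P. Caldero and B. Keller, \emph{From triangulated categories to cluster algebras II}, Ann. Sci. \'Ecole Norm. Sup. 39 (2006).

\bibitem[CDE]{CDE} G. Cerulli Irelli, G. Dupont and F. Esposito, \emph{A homological interpretation of the transverse quiver Grassmannians}, Algebr. Represent. Theory 16 (2013).

\bibitem[CEFR]{CEFR} G. Cerulli Irelli, F. Esposito, H. Franzen and M. Reineke, \emph{Cell decompositions and algebraicity of cohomology for quiver Grassmannians}, Adv. Math. 379 (2021).

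\bibitem[Ch]{Ch} M.-W. Cheung, \emph{Theta functions and quiver Grassmannians}, preprint, 2019.

\bibitem[CFK]{CFK} I. Ciocan-Fontanine and B. Kim, \emph{Big $I$-functions}, Adv. Stud. Pure Math. 69 (2016).

\bibitem[Co]{Co} T. Coates, \emph{The quantum Lefschetz principle for vector bundles as a map between Givental cones}, preprint, 2014.

\bibitem[DWZ]{DWZ} H. Derksen, J. Weyman and A. Zelevinsky, \emph{Quivers with potentials and their representations II}, J. Amer. Math. Soc. 23 (2010).

\bibitem[Dub]{Dub} B. Dubrovin, \emph{Geometry and analytic theory of Frobenius manifolds}, Proceedings of the ICM, Berlin, 1998.

\bibitem[Du]{Du} G. Dupont, \emph{Transverse quiver Grassmannians and bases in affine cluster algebras}, Algebra Number Theory 4 (2010).

\bibitem[DT]{DT} G. Dupont and H. Thomas, \emph{Atomic bases of cluster algebras of types $A$ and $\tilde A$}, Proc. Lond. Math. Soc. 107 (2013).

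\bibitem[ES]{ES} G. Ellingsrud and S. A. Str{\o}mme, \emph{On the Chow ring of a geometric quotient}, Ann. of Math. 130 (1989).

\bibitem[ER]{ER} J. Engel and M. Reineke, \emph{Smooth models of quiver moduli}, Math. Z. 262 (2009).

\bibitem[GHKK]{GHKK} M. Gross, P. Hacking, S. Keel and M. Kontsevich, \emph{Canonical bases for cluster algebras}, J. Amer. Math. Soc. 31 (2018).

\bibitem[GPS]{GPS} M. Gross, R. Pandharipande and B. Siebert, \emph{The tropical vertex}, Duke Math. J. 153 (2010).

\bibitem[GK]{GK} W. Gu and E. Kalashnikov, \emph{A rim-hook rule for quiver flag varieties}, Selecta Math. 30 (2024).

\bibitem[IK]{IK} H. Iritani and Y. Koto, \emph{Quantum cohomology of projective bundles}, arXiv:2307.03696.

\bibitem[IMM]{IMM} H. Iritani, E. Mann and T. Mignon, \emph{Quantum Serre theorem as a duality between quantum $D$-modules}, Int. Math. Res. Not. (2016).

\bibitem[KY]{KY} S. Keel and T. Y. Yu, \emph{The Frobenius structure theorem for affine log Calabi--Yau varieties containing a torus}, Ann. of Math. 198 (2023).

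\bibitem[KQ]{KQ} Y. Kimura and F. Qin, \emph{Graded quiver varieties, quantum cluster algebras and dual canonical basis}, Adv. Math. 262 (2014).

\bibitem[LLZ]{LLZ} K. Lee, L. Li and A. Zelevinsky, \emph{Positivity and tameness in rank 2 cluster algebras}, J. Algebraic Combin. 40 (2014).

\bibitem[Man]{Man} T. Mandel, \emph{Theta bases are atomic}, Compos. Math. 153 (2017).

\bibitem[MQ]{MQ} T. Mandel and F. Qin, \emph{Bracelets bases are theta bases}, arXiv:2301.11101.

\bibitem[Me]{Me} J. Meng, preprint on the quantum cohomology of the $3$-Kronecker moduli space of dimension vector $(2,3)$, 2024.

\bibitem[Nak]{Nak} H. Nakajima, \emph{Quiver varieties and cluster algebras}, Kyoto J. Math. 51 (2011).

\bibitem[NS]{NS} N. Nekrasov and S. Shatashvili, \emph{Supersymmetric vacua and Bethe ansatz}, Nuclear Phys. B Proc. Suppl. 192--193 (2009).

\bibitem[RS]{RS} N. Reading and S. Stella, \emph{Theta functions in acyclic affine type}, arXiv:2603.23429.

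\bibitem[Re]{Re} M. Reineke, \emph{Framed quiver moduli, cohomology, and quantum groups}, J. Algebra 320 (2008).

\bibitem[SZ]{SZ} P. Sherman and A. Zelevinsky, \emph{Positivity and canonical bases in rank 2 cluster algebras of finite and affine types}, Mosc. Math. J. 4 (2004).

\bibitem[We]{We} R. Webb, \emph{The abelian-nonabelian correspondence for $I$-functions}, Int. Math. Res. Not. (2023).

\bibitem[Wo]{Wo} C. Woodward, \emph{Quantum Kirwan morphism and Gromov--Witten invariants of quotients I}, Transform. Groups 20 (2015).

\bibitem[Zh]{Zh} Y. Zhou, \emph{Quasimap wall-crossing for GIT quotients}, Invent. Math. 227 (2022).

\end{thebibliography}

\end{document}
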